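\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newtheorem{claimx}{\bf Claim}
\newcommand{\gap}{\mathop{\mathrm{gap}}}
\renewenvironment{proof}{{\bf Proof:}}{\hspace*{\fill}$\Box$\par\vspace{2mm}}

\title{Convex Polyhedra with Short Rational Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\pagestyle{plain}
\maketitle

\begin{abstract}
We prove that every triconnected planar graph with $n$ vertices can be drawn as a convex polyhedron whose vertex coordinates are rational numbers with $O(\log^{13} n)$ bits. The faces are exactly planar and may have any number of sides. The best previous bound on the number of bits was linear in $n$.
\end{abstract}

\section{Introduction}

Every triconnected planar graph has a strictly-convex drawing in the plane on a grid of polynomial size~\cite{br}. By Steinitz's theorem~\cite{st}, it also has a convex drawing in three dimensions: it is the graph of a convex polyhedron, whose vertex coordinates can be taken rational. The \emph{quantitative Steinitz problem} asks how large these numbers have to be; see~\cite[Problem~4.16]{zi} and~\cite{rg}. The main result of this paper is that a polylogarithmic number of bits per coordinate always suffices.

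Onn and Sturmfels~\cite{os} obtained integer coordinates with $O(n^3\log n)$ bits, where $n$ is the number of vertices. Richter-Gebert~\cite{rg} reduced this to $O(n^2)$ bits, and Rib\'o Mor, Rote, and Schulz~\cite{rrs} to $O(n)$ bits; together with~\cite{bs}, their method gives a grid of side $O(147.7^n)$. Better bounds are known for special classes. Demaine and Schulz~\cite{ds} placed stacked polyhedra on a polynomial grid, Igamberdiev and Schulz~\cite{is} did the same for their duals, and Pak and Wilson~\cite{pw} found subexponential grids for certain triangulations. For general polyhedra we know of no earlier sublinear bound on the number of bits, for either integer or rational coordinates.

There are two obstacles. The first is geometric: the usual constructions produce exponentially small features~\cite{eg}. The second is arithmetic. If all faces are triangles, then a realization without small features can be rounded. In general, however, rounding destroys the planarity of the faces, and the corrections needed to restore it spread through the whole polyhedron. Most of this paper is devoted to the second obstacle.

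We prove that every convex polyhedron with $n$ vertices has a combinatorially equivalent realization with rational coordinates of $O(\log^{13} n)$ bits (Theorem~\ref{th:main}). Equivalently, its vertices have integer homogeneous coordinates of quasi-polynomial size. We have not tried to optimize the exponent.

Our starting point is the work of Angelini \emph{et al.}~\cite{morph} on morphs of convex drawings. Extending the proof of Steinitz's theorem by Barnette and Gr\"unbaum~\cite{bg}, they dismantle a graph by removing paths and triples of paths, and they suggest that such removals should help to control the size of a drawing. They also exploit the fact that convexity becomes a linear condition once one coordinate is fixed. Both ideas reappear in our proof, which has three ingredients.

The first ingredient is a decomposition into triples of paths that has logarithmic depth. It yields a real realization whose features are at worst quasi-polynomially small (Section~\ref{se:tripods}). Partitions into such \emph{tripods} are also used in~\cite{dj}, and a hierarchy of logarithmic depth underlies~\cite{ds}.

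The second ingredient is a linearization. We fix one coordinate of every vertex and one slope of every face, so that planarity of the faces becomes a linear system. This system has about as many equations as unknowns. By setting aside some vertices and faces, and by making some edges parallel to a coordinate plane, we dispose of a constant fraction of the equations in every part of the graph (Section~\ref{se:sparse}).

The third ingredient is a locality theorem for the remaining system: a relation that it implies among $h$ unknowns already follows from $O(h)$ of its equations (Section~\ref{se:stresses}). With planar separators, we then round the real solution so that each unknown depends on only polylogarithmically many equations (Section~\ref{se:algorithm}).

Different vertices of our polyhedra have different denominators. Thus we do not settle whether every convex polyhedron fits on an integer grid of subexponential size. We also leave open whether $O(\log n)$ bits suffice for rational coordinates.

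\section{Definitions and Preliminaries}

{\bf Plane Graphs and Radial Graphs.} Throughout, $G$ is a triconnected plane graph with $n\geq4$ vertices. Until the last proof we assume that its outer face is a triangle $r_1r_2r_3$. The vertices and edges of this triangle are \emph{external}, and the others are \emph{internal}.

The \emph{radial graph} $R$ has a \emph{black node} for each vertex of $G$, a \emph{white node} for each face, and an edge for each incidence. It has one face $(u,f,v,g)$ for each edge $uv$ of $G$, where $f$ and $g$ are the faces to the left and to the right of $uv$. The triconnectivity of $G$ amounts to the fact that $R$ is simple and that each of its $4$-cycles bounds a face. For a node set $U$, we write $N(U)$ for the set of its neighbors outside $U$, and $N[U]=U\cup N(U)$.

{\bf Sizes.} Let $\lambda=n^{-\log n}$. A positive number is \emph{moderate} if it lies between $\lambda^{c}$ and $\lambda^{-c}$ for an absolute constant $c$. A rational number \emph{has $\ell$ bits} if its numerator and denominator have at most $\ell$ bits.

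{\bf Placements.} Give each node $a$ a triple $(x_a,y_a,z_a)$, and let $p_a=(x_a,y_a)$. A black node stands for a point, and a white node $b$ for the plane $z=z_b-y_bx+x_by$. The height of the plane $b$ above the point $a$ is
\[
\gap(a,b)=z_b-z_a-x_ay_b+x_by_a .
\]
A \emph{placement} of a subgraph of $R$ is an assignment of triples with gap zero on every edge. Equivalently, $z_t-z_s=\det(p_s,p_t)$ for adjacent nodes $s$ and $t$. Hence an assignment $p$ on a connected subgraph extends to a placement if and only if every facial walk has signed area zero.

For a face $(u,f,v,g)$ with $p_u\neq p_v$, area zero means that $p_f-p_g=\omega_{uv}(p_v-p_u)$ for some number $\omega_{uv}$, the \emph{weight} of $uv$. Summing around a vertex $u$ gives $\sum_v\omega_{uv}(p_v-p_u)=0$. A placement of $R$ is \emph{proper} if $p_{r_1},p_{r_2},p_{r_3}$ are not collinear and every internal edge has positive weight. The theorems of Tutte~\cite{tu} and Maxwell, see~\cite[Sections~12 and~13]{rg}, give the following.

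\begin{lemma}\label{le:tutte}
In a proper placement, $p$ is a strictly-convex drawing of $G$, and the black triples are the vertices of a convex polyhedron with graph $G$. Any positive weights on the internal edges and any external triangle arise from a proper placement.
\end{lemma}

{\bf Forests.} Let $L$ be the weighted Laplacian of $G$, let $L[A]$ be its principal submatrix on a set $A$, and let $I$ be the set of internal vertices. A forest is \emph{rooted} if each of its trees contains exactly one external vertex. Its weight is the product of its edge weights.

\begin{lemma}\label{le:forests}
Consider a proper placement whose external triangle has area $1/2$. If $a,b,c$ lie on a common internal face, then $|\det(p_b-p_a,p_c-p_a)|=Z_{abc}/\det L[I]$, where $Z_{abc}$ is the total weight of the rooted spanning forests with $a,b,c$ in three different trees.
\end{lemma}

\begin{proof}
The vectors $1,x,y$ span the kernel of the internal rows of $L$. By the duality between complementary minors, the determinant is, up to sign, the minor of these rows that omits the columns $a,b,c$, divided by $\det L[I]$. By the all-minors matrix-tree theorem~\cite{ch}, that minor is a signed sum over the stated forests. The sign is that of the bijection between $a,b,c$ and $r_1,r_2,r_3$. As in~\cite{fo}, all signs agree, because three disjoint paths between two faces respect the cyclic order.
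\end{proof}

{\bf Schnyder Woods.} One can give each internal vertex three \emph{outgoing} edges, of colors $1,2,3$, with the following properties~\cite{sc,dtv,fe}.
\begin{itemize}
\item[(S1)] Every internal edge is outgoing at one or both of its ends.
\item[(S2)] Following color $i$ from $v$ gives a path $P_i(v)$ to $r_i$. These three \emph{monochrome paths} pairwise share only $v$.
\item[(S3)] Let $D_i(v)$ be the closed region bounded by the two paths $P_j(v)$ with $j\ne i$ and by the external edge joining their ends. If an internal vertex $u$ lies in $D_i(v)$, then $D_i(u)\subseteq D_i(v)$.
\end{itemize}

\section{Tripod Decompositions}\label{se:tripods}

In this section we construct a real placement without tiny features.

\begin{lemma}\label{le:paths}
Let $P$ be a monochrome path and $v$ an internal vertex. Then (i) $P$ is induced; (ii) the vertices of $P$ in the interior of $D_i(v)$ are consecutive; and (iii) $P$ does not meet all three paths $P_i(v)-v$.
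\end{lemma}

\begin{proof}
Let $j$ be the color of $P$.

(i) Suppose that $ab$ is a chord, with $a$ before $b$. By (S2) it is not outgoing at $a$, so it is outgoing at $b$ in a color $k\neq j$. For the third color $l$, (S3) gives $D_l(a)=D_l(b)$. The boundary of this region contains $ba$, but its two edges at $a$ are outgoing at $a$, a contradiction.

(ii) Let $u,w,w'$ occur in this order on $P$, with $w$ not in the interior of $D_i(v)$. Then $w\in D_k(v)$ for some $k\neq i$. If $k\neq j$, then $w'\in D_k(w)\subseteq D_k(v)$. If $k=j$, then $D_l(w)\subseteq D_l(u)$ for both colors $l\neq j$, whence $u\in D_j(u)\subseteq D_j(w)\subseteq D_k(v)$. So $u$ or $w'$ is not in the interior of $D_i(v)$.

(iii) Let $k,l$ be the other two colors, and suppose that $P$ meets $P_k(v)-v$ in $u$ and later meets $P_l(v)-v$ in $w$. Then $w\in D_l(u)\subseteq D_l(v)$, which is impossible.
\end{proof}

We decompose $I$ recursively, starting with $H=I$. Choose $v\in H$ such that the interior of each $D_i(v)$ contains at most $2|H|/3$ vertices of $H$. To see that $v$ exists, sort $H$ by the number of faces in $D_i(\cdot)$. By (S3), all vertices in the interior of $D_i(v)$ precede $v$, so each color excludes fewer than $|H|/3$ vertices.

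Follow each $P_i(v)$ up to its first vertex outside $H$. These three paths are the \emph{legs} of a \emph{tripod} with \emph{center} $v$. Their last vertices are its \emph{feet}, and the rest is a tree, its \emph{body}. Now recur on the intersections of $H$ with the interiors of $D_1(v),D_2(v),D_3(v)$. By Lemma~\ref{le:paths}(ii), a monochrome path that leaves $H$ never returns. Hence the bodies partition $I$, and the tripods form a tree with $O(\log n)$ levels.

Every foot is external or lies in the body of a proper ancestor. Therefore \emph{two legs share at most one vertex}: otherwise each would have its foot in the body of the other's tripod. By Lemma~\ref{le:paths}, no leg contains all three feet of a tripod, or all vertices of a face. Call three distinct vertices \emph{scattered} if no leg contains them all.

\begin{lemma}\label{le:routing}
If $a,b,c$ are scattered, then there are $O(\log n)$ tripods and a rooted forest, spanning their bodies and $r_1,r_2,r_3$, that has $a,b,c$ in different trees and omits at most two edges of each of these bodies.
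\end{lemma}

\begin{proof}
Put tokens on $a,b,c$. Visit the tripods, children before parents, skipping those whose body holds no token. We move the tokens from the body to the feet, keeping them scattered.

A token is a \emph{leader} if it is not at the center and is the token nearest to the foot on its leg. At most one token on the tripod is not a leader, since otherwise all three would lie on one leg. Let $t$ be this token if it exists, and any token in the body otherwise.

Move each other token of the body to the foot of its leg, and cut the body edge that leads from its old position towards the center. At most one leg of the decomposition contains both tokens other than $t$. So some foot is unoccupied and does not lie on such a leg. No edge has been cut between $t$ and this foot, and we move $t$ there.

Add to the forest the uncut body edges and the edges by which tokens left the body. Each piece of the body is thereby attached to exactly one foot, which holds a token. In the end the tokens occupy $r_1,r_2,r_3$. The tripods that move one token form a chain of ancestors, so there are $O(\log n)$ of them.
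\end{proof}

\begin{theorem}\label{th:real}
Graph $G$ has a proper placement with coordinates of absolute value $n^{O(1)}$ in which the following are moderate: the weights of the internal edges, the edge lengths and the areas of the triangular faces in the drawing $p$, and $\gap(a,b)$ for every internal face $b$ and every vertex $a$ not on $b$.
\end{theorem}

\begin{proof}
Give weight $n^3$ to the body edges and weight $1$ to the other internal edges. Put the external vertices at $(0,0),(1,0),(0,1)$, in the orientation for which the polyhedron lies below its internal faces. Give one white node the triple $(0,0,0)$. Then all coordinates are polynomially bounded.

Let $B$ be a body, with $k$ edges and unweighted Laplacian $L_B$. Then $L[B]\preceq n^3L_B+2n\,\mathrm{Id}$. By the matrix-tree theorem, the determinant of the latter matrix is a sum over the subsets of body edges, in which each chosen edge contributes $n^3$ and each component at most $2n^2$. Thus
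\[
\det L[B]\leq 2n^2\,n^{3k}(1+2/n)^k\leq15\,n^{3k+2}.
\]
Let $a,b,c$ be scattered vertices of an internal face. Let $F$ be the forest of Lemma~\ref{le:routing} and $U$ the union of its bodies. The rooted spanning forests containing $F$ have total weight $\omega(F)\det L[I\setminus U]$. By Fischer's inequality, $\det L[I]\leq\det L[I\setminus U]\prod_B\det L[B]$. Each body contributes at least $n^{3k-6}$ to $\omega(F)$. By Lemma~\ref{le:forests},
\[
|\det(p_b-p_a,p_c-p_a)|\geq\alpha:=(15n^8)^{-O(\log n)}.
\]
The ends of any edge of an internal face form a scattered triple with some third vertex of that face. Hence all edge lengths and all face angles in $p$ are at least $\alpha/2$, and triangular faces have area at least $\alpha/2$.

Finally, $\gap(\cdot,b)$ is an affine function on the polyhedron that is minimal exactly on $b$. So its minimum over the vertices not on $b$ is attained at a neighbor $a$ of a vertex $v$ of $b$. One of the two edges $vu$ of $b$ forms with $va$, outside $b$, an angle between $\alpha/2$ and $\pi-\alpha/4$. This edge is internal; let $b'$ be its other face. Then $\gap(a,b)\geq\gap(a,b)-\gap(a,b')=\omega_{uv}|\det(p_u-p_v,p_a-p_v)|=\Omega(\alpha^3)$.
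\end{proof}

\section{Reduction to a Sparse Linear System}\label{se:sparse}

Once all $x$-coordinates are fixed, the equations of a placement are linear in $y$ and $z$. However, $R$ has almost twice as many edges as nodes, so there is next to no freedom. A node of degree three can be set aside and later recovered from its neighbors. We now show what to do in the parts of $R$ that have no such nodes.

A \emph{tube} is the quotient of the square grid by a translation $(3,j)$ with $|j|\leq3$. Its columns form three \emph{rails}, its other edges are \emph{rungs}, and its faces form three \emph{bands}. Number the rails $0,2,4$ and the bands $1,3,5$ in cyclic order. A \emph{ring} is a $6$-cycle of the radial graph with one node of each number, in this order. A \emph{stretch} is the part of the tube between a ring and its translate by $(0,K)$, where $K$ is a large constant. Let $Z_*$ be the placement of a ring whose nodes $0,\dots,5$ have the triples
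\[
(0,2,0),\ (-1,3,2),\ (1,-1,0),\ (2,0,2),\ (-1,-1,0),\ (-1,-3,2).
\]
Its opposite nodes have gap $6$.

\begin{lemma}\label{le:tube}
There is a constant $k$ such that, for every small $\epsilon>0$, every stretch has a placement with the following properties.
\begin{itemize}
\item[(a)] Every node is within $O(\epsilon)$ of the node of $Z_*$ with the same number.
\item[(b)] Every quadrilateral $(u,f,v,g)$ has $\omega_{uv}>0$ and $|p_u-p_v|,|p_f-p_g|\geq\epsilon^k$.
\item[(c)] Let $\eta\leq\epsilon^k$. Any $\ell$-bit placements of the two end rings within $\eta$ of this placement extend to a placement of the stretch within $\eta\epsilon^{-k}$ of it, with $O(\ell+\log\frac1\eta)$ bits.
\end{itemize}
\end{lemma}

\begin{proof}
Call \emph{controls} the edges of rail $0$ other than the first and the last. We only consider $x$-coordinates for which each control has two ends of equal $x$ and two faces of equal $x$. This does not restrict the end rings. The quadrilateral of a control has area zero for all $y$.

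Each quadrilateral has an \emph{advancing} diagonal, whose nodes have the same number, and a \emph{side} diagonal. Area zero means that the first is $t$ times the second, and we orient them so that $t$ has the sign of the weight. Except at the controls, $x$ determines $t$, provided that the side diagonal has distinct $x$-coordinates. So, given $x$, the first ring, and the $y$-increments along the controls, we have a square linear system for $y$, and then $z$ is determined.

\emph{For generic $x$ this system is nonsingular, and the controls can produce any solution $(y,z)$ on the last ring.} It suffices to show this for one $x$, with $y=z=0$ on the first ring. We let $t=0$ on all but a few widely spaced quadrilaterals, so that nodes are merely repeated there. Each remaining quadrilateral performs a \emph{move}: it replaces one node of the current ring by a node with a new $x$-coordinate, whose $y$ and $z$ are determined by its two neighbors. A move is a bijection between the solution spaces of the two rings. We may move node $2$, $3$, or $4$, or move nodes $1$ and $5$ together to a common new $x$. At the two ends of the stretch node $1$ moves alone. All $x$-coordinates are chosen distinct unless they are required to be equal.

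The solutions on a ring form a $6$-dimensional space. Let $V_1\subset\dots\subset V_5$ consist of those supported on
\[
\{0\},\quad\{5,0,1\},\quad\{5,0,1,2\},\quad\{4,5,0,1,2\},\quad\{0,\dots,5\},
\]
respectively. As $x_1=x_5$, their dimensions are $1,2,3,4,6$. One control produces $V_1$. Suppose that a sequence $w_i$ of controls and of moves within the $i$-th set produces $V_i$. Let $w_{i+1}$ consist of $w_i$, a move at the newly added position or positions, and $w_i$ again.

The equation of an edge evaluates, at the $x$-coordinate of each end, an affine function given by $(y,z)$ at the other end. A nonzero affine function that vanishes at the old $x$-coordinate of a moved node does not vanish at the new one. Hence the move can make the new node nonzero. For $i=4$ it can give node $3$ any value, because nodes $2$ and $4$ vary independently in $V_4$. The second copy of $w_i$ leaves the new node unchanged and adds all of $V_i$. So $w_{i+1}$ produces $V_{i+1}$, and $w_5$ fits into a stretch if $K$ is large.

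For (a) and (b), start near $Z_*$ and let $x$ advance by about $\epsilon$ per step along rails $2,4$ and along the bands, with the sign that makes $t$ positive. Bands $1$ and $5$ can advance together, since $x_0-x_2=x_4-x_0$ in $Z_*$. At the first and last edge of rail $0$, give the side and advancing diagonals $x$-extents $\epsilon^2$ and $\epsilon^3$. Perturb $x$ to make it generic. Then every $t$ is positive and $O(\epsilon)$. Impose $t=\epsilon$ at the controls and solve for $y$ and $z$. The resulting placement satisfies (a) and has positive weights.

For (c), round the inner $x$-coordinates and all but six of the control increments, and solve for the rest. This extension is one of finitely many fixed rational maps, and it is regular at our placement. Consider the least absolute value among the lengths in (b) and the denominators of this map. Its supremum, over all placements of the above kind that satisfy (a) and have positive weights, is a positive semialgebraic function of $\epsilon$. It is therefore at least $\epsilon^{O(1)}$, which gives all the stated bounds.
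\end{proof}

Let $\rho$ be a constant much larger than $K$. A \emph{ball} consists of the nodes within distance $\rho$ of a black node. It is \emph{flat} if all its nodes have degree four.

\begin{lemma}\label{le:flat}
Let $v$ be the center of a flat ball. Then either $G-v$ is triconnected, or there is a stretch within distance $\rho/2$ of $v$ such that deleting its inner nodes and identifying its end rings gives the radial graph of a triconnected plane graph.
\end{lemma}

\begin{proof}
If $G-v$ is not triconnected, then $v$ belongs to a $3$-cut. So it lies on a $6$-cycle of $R$ with black nodes on both sides. As the ball is flat, it is the image of a ball of the square grid under a local isomorphism $\pi$.

Suppose that two grid nodes within distance $10K$ of the center have the same image. Then an orientation-preserving symmetry of the grid takes one to the other and preserves $\pi$ on a much larger ball. It is not a rotation, since $\pi$ is locally injective. Two independent translations of this kind would make the sphere a quotient of a torus by a covering map. So all these identifications are multiples of one translation $\tau$.

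The $6$-cycle does not lift to a closed cycle, which would bound just two faces. So $\tau$ exists and has even $\ell_1$-length at most six. The lengths two and four are excluded, because $R$ is simple and its $4$-cycles are facial. In terms of the grid formed by the black nodes, this means that $\tau=(3,j)$ with $|j|\leq3$, up to rotation. Thus $G$ is a tube near $v$. Cutting a stretch out of the middle of this tube creates no multiple edge and no non-facial $4$-cycle in $R$.
\end{proof}

Fix a maximal family of disjoint flat balls of $R$. Apply Lemma~\ref{le:flat} to them one after the other, each time deleting the center or cutting out a stretch. This produces a triconnected plane graph $G_1$. Let $G_2$ be $G$ without the deleted centers.

Fix also a maximal independent set of degree-$3$ nodes of $R$ that contains the outer face. These nodes and the inner nodes of the chosen stretches are \emph{postponed}. For each deleted center $v$ we will select an edge $uv$, called \emph{level}. Its quadrilateral $(u,f,v,g)$ is also called \emph{level}, and $u,v$ are \emph{twins}, as are $f,g$. A choice of $x$-coordinates is \emph{admissible} if twins have equal $x$. Let $R^\circ$ be obtained from $R$ by removing the postponed nodes and one edge of each level quadrilateral. For admissible $x$, the equation of that edge follows from the other three.

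\begin{lemma}\label{le:reference}
One can select the level edges, an admissible $x^\circ$, and a moderate $\eta$ so that the following holds. Every admissible $x$ within $\eta^2$ of $x^\circ$ belongs to a real placement $\Pi$ of $R^\circ$ with coordinates at most $\lambda^{-O(1)}$ in absolute value. Moreover, every $\ell$-bit placement of $R^\circ$ that has the same $x$ and is within $\eta^2$ of $\Pi$ extends to a proper placement of $R$ with $O(\ell+\log^2n)$ bits.
\end{lemma}

\begin{proof}
Start with the placement of $G_1$ given by Theorem~\ref{th:real}. Let $\epsilon=\lambda^{c_1}$ and $\eta=\lambda^{c_2}$, where $c_1$ is a large constant and $c_2$ is large compared with $c_1$.

\emph{Restoring the stretches.} Represent each node by the vector $(1,x,y,z)$, so that the gap is a nondegenerate bilinear form. Apply a linear map $M$ of positive determinant to the black vectors, and its inverse adjoint to the white ones. If the first coordinates stay positive, then rescaling them to $1$ gives a new placement. The sign of $\omega_{uv}$ is preserved, since it records the orientation of $f,g$ as a basis of the annihilator of $u,v$.

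The \emph{frame} of a ring is the positively oriented basis formed by its three black vectors and a unit vector annihilated by its three white vectors. If opposite nodes have moderate gaps, then the inverse of the frame has moderate norm. The map between two such frames carries one ring to the other, up to positive factors.

Let $Z$ be the ring of $G_1$ at which a stretch was cut out. Place the stretch by Lemma~\ref{le:tube}, and let $M_0$ and $M_1$ carry its outer and inner end ring to $Z$. Apply $M_0$ to the stretch and $M_0M_1^{-1}$ to everything inside $Z$. By (a), the latter map is within $\epsilon\lambda^{-O(1)}$ of the identity. Do this for all stretches, from the outside in. We obtain a proper placement $\Pi_2$ of $G_2$ with moderate weights and edge lengths, in which the nodes of $G_1$ have moved by only $\epsilon\lambda^{-O(1)}$.

\emph{Restoring the centers.} The four neighbors of a deleted center $v$ lie on one face of $G_2$. Each has moderate distance from the convex hull of the other three. Indeed, in $G_1$ the sum of the gaps to the faces at a vertex is zero at that vertex and moderate at all others.

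Rotate all points $p$ so that the $x$-differences along the edges, and between any two of these four neighbors, are moderate. This is possible because only $O(n)$ pairs are involved. Let $u$ be the neighbor of $v$ with the second smallest $x$, and declare $uv$ level. Some convex combination of the other three neighbors, with moderate coefficients, has the same $x$ as $u$. Put $p_v$ halfway between this point and $p_u$. Then $\sum_w\gamma_w(p_w-p_v)=0$ over the four neighbors $w$, with moderate $\gamma_w$. Give the edges $vw$ the weights $\eta\gamma_w$, and accordingly split the white node of the face into four nodes within $\eta\lambda^{-O(1)}$ of it. The resulting $x$-coordinates $x^\circ$ are admissible.

Now let $x$ be as in the statement. Give each internal edge that is not level the weight $(x_f-x_g)/(x_v-x_u)$, and keep the weights of the level edges. Each weight changes by a factor $1\pm\eta\lambda^{-O(1)}$, and $x$ is in equilibrium at the internal vertices. Define $y$ on the vertices by equilibrium, with the same external values. The weights then determine $y$ on the faces, and $z$, up to constants, which we match with $\Pi_2$. This is $\Pi$.

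The inverse of the matrix $L[I]$ of $G_2$ has moderate norm, and each center is a weighted average of its neighbors. Hence $\Pi$ is within $\eta\lambda^{-O(1)}$ of $\Pi_2$ and of the chosen points $p_v$.

\emph{Extending.} Let a rational placement of $R^\circ$ near $\Pi$ be given. Fill the stretches by Lemma~\ref{le:tube}(c). Compute each postponed node of degree three from its three equations. Their determinant is moderate in absolute value by Theorem~\ref{th:real}: it is twice the area of a triangular face, or the product of a weight and a gap. All nodes remain within $\eta\lambda^{-O(1)}$ of $\Pi_2$, so the edges of $G_2$ keep positive weights. The edges at the centers have positive weights because their nodes are within $\eta^2$ of $\Pi$.
\end{proof}

\begin{lemma}\label{le:sparse}
There is a constant $c>0$ with the following property. If a subgraph $S$ of $R$ with $N$ nodes contains no postponed node and no complete level quadrilateral, then it has at most $(2-c)N$ edges.
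\end{lemma}

\begin{proof}
We may assume that $S$ is connected and $N\geq5$. By Euler's formula, $s:=2N-|E(S)|=4+\sum_f(|f|/2-2)$. So at most $6s$ nodes lie on faces of length at least six. Every other node is surrounded by faces of $R$. Its degree is then at least four, since a node of degree three in $R$ is postponed or has a postponed neighbor.

Call a node \emph{irregular} unless it is surrounded by exactly four faces of $R$. As the average degree is below four, the irregular nodes have total degree $O(s)$. Every node is within distance $3\rho+1$ of an irregular one. Otherwise, by the maximality of our family, $S$ would contain one of the chosen balls with all its edges. Hence $N=O(s)$.
\end{proof}

\section{Stresses of the Linear System}\label{se:stresses}

In this section $x$ is \emph{generic}: it is admissible and otherwise algebraically independent. Put $X_a=(1,x_a)$ for all nodes, $Y_a=(-z_a,y_a)$ for black nodes, and $Y_b=(z_b,-y_b)$ for white nodes. The equation of an edge $ab$ becomes
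\[
Y_a\cdot X_b+Y_b\cdot X_a=0 .
\]
Apart from the twins, this is the system of bipartite rigidity~\cite{knn}, and we call its solutions $Y$ \emph{flexes}. For each $2\times2$ matrix $A$ there is a \emph{trivial} flex, with $Y_a=AX_a$ on black nodes and $Y_b=-A^{T}X_b$ on white nodes. A \emph{stress} $\theta$ assigns a real number to each edge. It is \emph{balanced} at $a$ if $\sum_b\theta_{ab}X_b=0$.

\begin{lemma}\label{le:independent}
Let $\theta$ be a stress on $R$ minus the outer face. Suppose that $\theta$ is balanced everywhere, except that for the twins of one fixed color we only require the two sums to cancel. Then $\theta$ vanishes outside the level quadrilaterals.
\end{lemma}

\begin{proof}
Identify the twins of that color. This gives a balanced stress on the radial graph of the graph $G'$ obtained by contracting, or by deleting, all level edges. It suffices to show that such a stress is zero for one admissible $x$, and we take $x^\circ$.

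The stress is a circulation from black to white. So it is the difference of a potential $\nu$ on the edges of $G'$, with $\nu=0$ on the external edges. Balance at the white nodes gives $\nu_{uv}(x_v-x_u)=\varphi_v-\varphi_u$ for a function $\varphi$ that vanishes on the external vertices. Balance at the black nodes gives $\sum_v\omega_{uv}(\varphi_v-\varphi_u)=0$ at each internal vertex $u$, where $\omega_{uv}=(x_f-x_g)/(x_v-x_u)>0$. By the maximum principle $\varphi=0$, so $\nu=0$.
\end{proof}

\begin{theorem}\label{th:local}
There is a constant $C$ such that, if a stress on $R^\circ$ is balanced at all but $h$ nodes, then at most $Ch$ nodes are incident to edges with nonzero stress.
\end{theorem}

\begin{proof}
A large support would carry many local flexes. We show that multiplying the stress by one of them would contradict Lemma~\ref{le:independent}.

Let $\theta$ be the stress. Take its nonzero edges outside the level quadrilaterals, and call their ends \emph{core} nodes. Let $S$ consist of these edges and of all level quadrilaterals that contain a core node. Any other level quadrilateral with nonzero stress contains an unbalanced node, and so does each component of $S$, by Lemma~\ref{le:independent}. So we may assume that $S$ is connected and $h\geq1$. We must show that the number $N$ of core nodes is $O(h)$.

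Give each half of an edge $ab$ its own coefficient, $\theta^a_{ab}$ or $\theta^b_{ab}$, initially equal to $\theta_{ab}$. At each unbalanced node $a$, change at most two coefficients so that $\sum_b\theta^a_{ab}X_b=0$. At most $2h$ edges now have unequal halves. Call them \emph{special}, and let $B$ be the set of their ends.

\begin{claimx}\label{cl:sets}
There are $\Omega(N)-O(h)$ disjoint, pairwise non-adjacent, connected node sets $U_i$ of $S-B$ with $|N[U_i]|=O(1)$ and with the following properties. Every level quadrilateral that meets $N[U_i]$ lies in $U_i$. Some flex of $S$ vanishes outside $U_i$ and is nonzero at a core node.
\end{claimx}

\begin{proof}
The equations of a level quadrilateral say that $Y_u\cdot X_f$, $Y_v\cdot X_f$, $-Y_f\cdot X_u$, and $-Y_g\cdot X_u$ are equal. If it has $k$ core nodes, it thus imposes $k-1$ conditions on the core. Let $e$ be the total number of conditions that $S$ imposes on the core.

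Form $S'$ by replacing each level quadrilateral with a shortest subpath through its core nodes. This path has $k-1$ edges, unless the core nodes are just two twins. In that case it has two edges and a \emph{middle} node. If there are $j$ middle nodes, then $s:=2|V(S')|-|E(S')|=2N-e+j$.

Each middle node occurs twice on facial walks. A walk with $t\geq1$ occurrences has length at least $2t+4$, because occurrences are at least four steps apart and a face of length four would be the level quadrilateral itself. Hence $s\geq2j$. By Lemma~\ref{le:sparse}, $2N-e\geq s/2\geq cN/2$.

Treat each level quadrilateral together with its neighbors as one node. For any fixed $\delta>0$, the separator theorem~\cite{lt} lets us delete $\delta N+O(h)$ nodes, including $B$, so that the remaining components have bounded size and their nodes have bounded degree in $S$. Set $Y=0$ on the deleted nodes. For small $\delta$, the core unknowns still outnumber the conditions by $\Omega(N)-O(h)$. Each component accounts for only $O(1)$ of this surplus. Let the $U_i$ be the components with positive surplus.
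\end{proof}

For a flex $Y$ of $S$, define its \emph{defect} at $a$ as $\Delta_a(Y)=\sum_b\theta^a_{ab}Y_b$. Here, and in all sums around nodes below, two twins count as one node and their sums are added. The first step of the next proof is a standard argument for generic frameworks; compare~\cite{co}.

\begin{claimx}\label{cl:defect}
For all but $O(h)$ indices $i$, every defect that is supported in $N[U_i]$ is supported on at most two nodes.
\end{claimx}

\begin{proof}
Let $Y$ vanish on $B$. As $x$ is generic, the rank of the system in the unknowns outside $B$ is constant under small changes of $X$ that keep twins equal. So $Y$ extends differentiably along any such change $\dot X$. Differentiate the equations and add them with coefficients $\theta$. The terms in $\dot Y$ cancel by balance, leaving $\sum_a\dot X_a\cdot\Delta_a(Y)=0$. Hence $\Delta(Y)=0$.

It follows that all defects together span a space of dimension at most $2|B|$. Among the defects supported in some $N[U_i]$, choose a basis of their span. Its supports cover a set $W$ of $O(h)$ nodes, which contains the support of every such defect. Contracting the sets $U_i$ that avoid $W$ gives a planar bipartite graph between them and $W$. So only $O(h)$ sets meet $W$ or have three neighbors in $W$.
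\end{proof}

Let $\Omega_i$ be the plane graph formed by the edges incident to $U_i$ and by a star in each face of $S$ that joins all corners of that face at nodes of $U_i$. Since the sets are disjoint and connected, the stars can be drawn disjointly. Then $\Omega_i$ minus the points $N(U_i)$ is connected and is disjoint from every other $\Omega_j$. The faces of $\Omega_i$ divide the special edges into \emph{blocks}, forming a partition $\pi_i$.

\begin{claimx}\label{cl:topology}
There are $O(h)$ distinct blocks, and only $O(h)$ indices $i$ have three or more blocks. Among the sets $U_i$ with a given two-block partition, at most two have $N[U_i]$ containing a given pair of nodes.
\end{claimx}

\begin{proof}
Every face of $\Omega_i$, except the one containing $U_j$, lies in the face of $\Omega_j$ that contains $U_i$. So all blocks of $\pi_i$ but at most one lie in a single block of $\pi_j$. The blocks therefore form a cross-free family, which has $O(h)$ members. Moreover, two indices with at least three blocks each have no block in common.

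Of three sets with the same two-block partition, one, say $U_i$, has the other two in different faces of $\Omega_i$. Two common neighbors of the three sets would lie on both faces. Their removal would then disconnect $\Omega_i$, which is impossible.
\end{proof}

Discard the exceptional indices of Claims~\ref{cl:defect} and~\ref{cl:topology}. Send the matrix $\theta_{ab}X_aX_b^T$ along each edge, from its black end $a$ to its white end $b$, using on each half its own coefficient. This flow is conserved except at the midpoints of the special edges. Let $Q$ be its total divergence on one block of $\pi_i$, with $Q=0$ if there is only one block. The flux through any closed curve near $\Omega_i$ is a multiple of $Q$.

\begin{claimx}\label{cl:main}
Let $\alpha,\beta\in\mathbb R^2$ be nonzero, with $\alpha^TQ\beta=0$ and with $\beta\cdot X_b\neq0$ for all white $b\in N[U_i]$. Suppose that $\alpha$ is orthogonal to no black $X_a$, and to no nonzero partial sum of the terms $\theta^b_{ab}X_a$ around a white node $b$. Then every flex $Y$ that vanishes outside $U_i$ has $Y_a$ parallel to $\beta$ at all black core nodes. The same holds with the roles of the colors exchanged.
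\end{claimx}

\begin{proof}
The system is invariant under a change of basis for the vectors $X$ of one color, with the dual change for the vectors $Y$ of the other. It is also invariant under scaling $X_a$ and $Y_a$ together, with the inverse scaling of the stress on the edges at $a$. So we may take $\alpha=\beta=(1,0)$ and again $X_a=(1,x_a)$, and we must show that $y_a=0$ at black core nodes. One white node or twin pair outside $N[U_i]$ may have $X_b=(0,1)$ instead; call it \emph{infinite}.

The first entry of the flow has no flux near $\Omega_i$. So near $\Omega_i$ it has a potential $\nu$, which jumps by $\theta_{ab}$ across an edge $ab$, and by $0$ if $b$ is infinite.

A \emph{corner} $(b,a,b')$ with \emph{apex} $a$ is a subwalk of a facial walk. A flex assigns to it the increment $\delta=y_{b'}-y_b$. The increments satisfy:
\begin{itemize}
\item[(1)] around each node, $\sum\delta=0$;
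\item[(2)] around each face, $\sum\delta=0$ over the apexes of either color;
\item[(3)] around each face, $\sum x_a\delta=0$, where $a$ is the apex.
\end{itemize}
Conversely, any $\delta$ with these properties comes from a flex: (1) and (2) give $y$, and (3) says that the faces have area zero. We ignore the corners inside level quadrilaterals. They cancel in sums over two twins, and they can be filled in uniquely once (1) holds for these sums.

Let $\mathcal K$ be the space of those $\delta$ that satisfy (1)--(3) and vanish unless $b$ or $b'$ is in $U_i$. It contains the increments of $Y$. A flex coming from $\mathcal K$ has $y$ constant on each color in every component of $S-N[U_i]$ together with its neighbors. So it agrees there with a trivial flex. This trivial flex also defines it at an infinite node, where it gives $y=0$. Consequently its defect is supported in $N[U_i]$, and hence on at most two nodes.

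\emph{If $\delta\in\mathcal K$, then $\nu\delta\in\mathcal K$.} Thanks to the stars, $\nu$ has one value on all corners of a face at which $\delta$ can be nonzero. So $\nu\delta$ satisfies (2) and (3). Let $d_a$ be the sum of $\nu\delta$ around $a$. Summation by parts shows that $d_a$ is, up to sign, the second coordinate of the defect at $a$. Thus $d$ is nonzero on at most two nodes. Summing (2) and (3) over all faces gives $\sum d_a=0$ on each color and $\sum x_ad_a=0$. Nodes of one color have distinct $x$, twins being counted as one. Hence $d=0$, which is (1).

Multiplying by polynomials in $\nu$, we see that $\mathcal K$ contains the restriction of $\delta$ to each level set of $\nu$. So, around every node, the increments of $Y$ add up to zero on each level set of $\nu$.

Around a white node $b$, let $\xi$ denote the partial sums of the terms $\theta^b_{ab}X_a$, one for each corner. Their first coordinates are the values of $\nu$, up to sign and an additive constant. By the choice of $\alpha$, corners with equal $\nu$ have equal $\xi$. Summation by parts now gives
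\[
\sum_a\theta_{ab}\,y_aX_a=\pm\sum\xi\,\delta=0 .
\]
So the stress $\theta_{ab}y_a$, with $a$ the black end, is balanced at the white nodes, twins being summed. It is balanced at the black nodes because $\theta$ is balanced on $U_i$ and $y=0$ elsewhere. By Lemma~\ref{le:independent}, $y_a=0$ at every black core node.
\end{proof}

A core node of $U_i$ is balanced, so it has two core neighbors with distinct $x$. Hence the flex of Claim~\ref{cl:sets} is nonzero at core nodes of both colors. Consider now all remaining indices with one fixed partition, and thus one matrix $Q$.

If $Q$ has rank zero or two, then Claim~\ref{cl:main} applies with two independent vectors $\beta$. So there is no such index.

If $Q$ has rank one, choose nonzero $\alpha_0,\beta_0$ with $\alpha_0^TQ=0$ and $Q\beta_0=0$. Up to twins, at most one black node has $X$ orthogonal to $\alpha_0$, and at most one white node has $X$ orthogonal to $\beta_0$. By Claim~\ref{cl:topology}, at most two of the sets $N[U_i]$ contain both.

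Suppose that $N[U_i]$ has no such white node; the other case is symmetric. Apply Claim~\ref{cl:main} with $\beta_0$ and a generic $\alpha$. It shows that the direction orthogonal to $\beta_0$ can be read off from the flexes supported in $U_i$. So its slope is a rational function of the $x$-coordinates in $N[U_i]$, and this function commutes with M\"obius transformations of the white coordinates. Such a function of at most two white coordinates would equal one of them, which we have excluded. So it depends on at least three white nodes. By algebraic independence, the function is the same for all these indices $i$. Since $S$ has no $K_{3,3}$ minor, there are at most two of them.

Thus each of the $O(h)$ partitions belongs to $O(1)$ remaining indices. By Claim~\ref{cl:sets}, $N=O(h)$.
\end{proof}

\section{A Rounding Algorithm}\label{se:algorithm}

We first dismantle $R^\circ$, keeping $x$ generic. Let $T$ be the current induced subgraph, in which all neighborhoods are taken, and let $U$ be a set of its nodes. Consider the stresses on the edges incident to $U$ that are balanced on $U$. The \emph{step} at $U$ deletes every node of $U$ at whose edges all these stresses vanish. A generic such stress is nonzero at every surviving node of $U$. Restricting it and applying Theorem~\ref{th:local}, we get
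\begin{equation}\label{eq:survivors}
|U'|\leq C\,|N(U')|\quad\mbox{after the step, for every set $U'$ of survivors.}
\end{equation}

A step can be undone as follows. Given a solution on the smaller graph, \emph{read} its values on $N(U)$, solve the equations incident to $U$, and \emph{write} new values on all of $U$. This system is consistent, since every dependency among its left-hand sides involves only equations of the smaller graph. A step \emph{depends} on the steps that wrote the values it reads, and on the steps on which these depend.

\begin{lemma}\label{le:steps}
There is a sequence of $O(n)$ steps that deletes all of $R^\circ$, in which every step has $|U|=O(\log^5n)$ and $|N(U)|=O(\log^4n)$, and depends on $O(\log^6n)$ steps.
\end{lemma}

\begin{proof}
Take the breadth-first layers of $R$, and let $w=\Theta(\log^2n)$ be large enough. A \emph{window} consists of at most $w+1$ consecutive layers of $T$, so it has treewidth $O(w)$~\cite{rs}. Its \emph{inner} nodes will have all their neighbors in the window. Decompose a window recursively into \emph{regions}: a region consists of a separator of size $O(w)$ and two non-adjacent subregions, each with at most $2/3$ of its nodes. The depth is $O(\log n)$.

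We perform one step per region, from the bottom up, with the following invariant. After a region of height $t$ has been treated, every set $U$ of its remaining inner nodes satisfies $|U|\leq\kappa_t|N(U)|$, where $\kappa_t=(C+1)(t+1)$. Empty regions have height zero.

Let $\kappa=\kappa_{t-1}$. Perform the step at a set $U$ of inner nodes of the region that maximizes $|U|-(\kappa+1)|N(U)|$. The invariant for the two subregions gives $|U|\leq\kappa|N(U)|+O(\kappa w\log n)$, where the last term accounts for the separators of the region and of its ancestors. Also $|U|\geq(\kappa+1)|N(U)|$. Hence $|N(U)|=O(\log^4n)$ and $|U|=O(\log^5n)$.

To verify the invariant, let $V$ be a set of remaining inner nodes, with $q$ neighbors after the step. Let $m=|V\cap N(U)|$. Before the step, $U\cup V$ had at most $|N(U)|-m+q$ neighbors. So the choice of $U$ gives $|V\setminus U|\leq(\kappa+1)(q-m)$. By~(\ref{eq:survivors}), $|V\cap U|\leq C(q+m)$. As $\kappa\geq C$, we get $|V|\leq\kappa_tq$.

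We use two phases, in the spirit of Baker's shifting technique~\cite{ba}. In the first, the windows consist of the layers $kw,\dots,(k+1)w$, for integers $k$, and all but the two extreme layers are inner. By the invariant, the number of remaining nodes within $j$ layers of the middle of a window grows by a factor $1+\Omega(1/\log n)$ with each increase of $j<w/2$. By the choice of $w$, the middle layers are therefore empty. In the second phase, the windows lie between consecutive middle layers, and all their nodes are inner. Such a window has no neighbors, so the invariant shows that it ends up empty.

A step of the second phase depends only on the $O(\log n)$ steps of its ancestors. A step of the first phase depends on its $O(\log n)$ ancestors, and on the second-phase steps behind the $O(\log^5n)$ values that it and they read.
\end{proof}

\begin{theorem}\label{th:main}
Every triconnected planar graph with $n$ vertices is the graph of a convex polyhedron whose vertex coordinates are rational numbers with $O(\log^{13}n)$ bits.
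\end{theorem}

\begin{proof}
Suppose first that $G$ has a triangular face, and make it the outer face. Take $x^\circ$ and $\eta$ from Lemma~\ref{le:reference}, and the steps from Lemma~\ref{le:steps}. For each step, consider the matrix of the equations incident to $U$ in the unknowns on $U$. Choose a largest minor that is nonzero for generic $x$.

The product of these minors is a nonzero polynomial of degree $n^{O(1)}$. So it is nonzero at some admissible dyadic $x$ within $\eta^2$ of $x^\circ$ that has $O(\log^2n)$ bits. For this $x$, the space of dependencies of each step has its generic dimension. The subspace supported in the smaller graph has at least its generic dimension, so it is still the whole space. Hence all steps can still be undone.

Let $\Pi$ be the real placement that Lemma~\ref{le:reference} provides for $x$. Undo the steps in reverse order. In each one, set the unknowns outside the chosen minor to their values in $\Pi$, rounded to multiples of $2^{-b}$, and solve for the others.

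By Cramer's rule, a step writes integer combinations of the values it reads and of the rounded values, divided by one integer. All these integers have $O(\log^7n)$ bits. Since $\Pi$ solves the same equations, a step amplifies the distance from $\Pi$ by at most $2^{O(\log^7n)}$. Chains of dependent steps have length $O(\log n)$. So, for some $b=O(\log^8n)$, all values stay within $\eta^2$ of $\Pi$.

The denominator of a value divides $2^b$ times the product of the divisors of $O(\log^6n)$ steps. Thus we have a placement of $R^\circ$ with $O(\log^{13}n)$ bits. By Lemma~\ref{le:reference} it extends to a proper placement of $R$ with $O(\log^{13}n)$ bits, and Lemma~\ref{le:tutte} gives the polyhedron.

If $G$ has no triangular face, then by Euler's formula its dual has one. The dual has fewer than $2n$ vertices. Realize it as above, move the origin to the centroid of four affinely independent vertices, and take the polar polyhedron. Each vertex of the polar is determined by three vertices of a face, so the number of bits grows by only a constant factor.
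\end{proof}

\end{document}
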